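\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbN}{{\mathbb{N}}}
\newcommand{\bbQ}{{\mathbb{Q}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\wti}{\widetilde}
\newcommand{\la}{\lambda}
\newcommand{\te}{\vartheta}
\newcommand{\f}{\frac}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\allowdisplaybreaks \numberwithin{equation}{section}

\begin{document}

\title[The Inverse Spectral Problem for Zoll Surfaces of Revolution]
{Boundary Data Maps and the Inverse Spectral Problem \\ for Zoll Surfaces of Revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every real-analytic Zoll surface of revolution is determined by its Laplace spectrum among all smooth spheres of revolution. This answers a question raised by Zelditch in 1998. No genericity is assumed, the angular momenta of the eigenvalues are not part of the data, and it suffices to know the $j$th eigenvalue up to an error $o(j^{-1/2})$.

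The proof uses the Dirichlet-to-Neumann maps of spherical caps to derive a sum rule of definite sign. The sum rule excludes an arithmetic ambiguity in the labelling of the eigenvalue clusters. The same maps yield two smooth Zoll surfaces that have identical wave trace singularities but different spectra, answering a question of Guillemin and Hezari.
\end{abstract}

\maketitle

\section{Introduction} \label{s1}

Let $(\te,\varphi)$ be the usual spherical coordinates on $S^2$, suppose that
\begin{equation} \label{1.1}
h\in C^\infty([-1,1]) \text{ is real-valued and odd}, \quad |h|<1, \quad h(\pm1)=0,
\end{equation}
and consider the smooth Riemannian metric
\begin{equation} \label{1.2}
g_h=[1+h(\cos\te)]^2\,d\te^2+\sin^2(\te)\,d\varphi^2 .
\end{equation}
Its area is $4\pi$, and all of its geodesics are closed, of length $2\pi$. Conversely, call a smooth metric on $S^2$ a \emph{metric of revolution} if it is invariant under an effective circle action. Every metric of revolution with only closed geodesics is isometric to a constant multiple of some $g_h$, and it is real-analytic precisely when $h$ is real-analytic on $[-1,1]$ (see \cite[Theorem 4.13, Corollary 4.16]{Be78}). These are the \emph{Zoll surfaces of revolution}. The round sphere is $g_0$, and $\te\mapsto\pi-\te$ is an isometry between $g_h$ and $g_{-h}$.

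Denote by $0=\la_0(g)<\la_1(g)\leq\la_2(g)\leq\cdots$ the eigenvalues of the Laplacian of a metric $g$ on $S^2$. Zelditch \cite{Ze98} proved that isospectral real-analytic spheres of revolution are isometric, under nondegeneracy hypotheses on their geodesic flows and length spectra. Zoll surfaces violate these hypotheses, and in the introduction of \cite{Ze98} he recorded as unknown whether real-analytic Zoll surfaces of revolution are determined by their spectra. To our knowledge, this has remained open. We answer the question within the class of metrics of revolution, which is the setting of \cite{Ze98}. Theorem \ref{t4.5} states that for real-analytic $h$ and any smooth metric of revolution $\wti g$,
\begin{equation} \label{1.3}
\la_j(\wti g)-\la_j(g_h)\underset{j\to\infty}{=}o\big(j^{-1/2}\big)
\ \text{ implies that $\wti g$ is isometric to $g_h$.}
\end{equation}

In Section \ref{s2} we cut the sphere along a parallel and express the resolvent trace at angular momentum $m$ through the boundary data maps of the two caps. We then expand this trace as $m\to\infty$.

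The spectrum of $g_h$ consists of clusters of $2k+1$ eigenvalues,
\begin{equation} \label{1.4}
\la_{k,m}=k(k+1)+B(|m|/N)+O\big(N^{-1}\big), \quad |m|\leq k, \quad N=k+\tfrac12,
\end{equation}
where $B$ is a smooth function on $[0,1]$, the \emph{band function}. In Section \ref{s3} we compute a Stieltjes transform of $B$. It shows that $B$ determines $h^2$, and it yields the sum rule
\begin{equation} \label{1.5}
\int_0^1 \big(t-\tfrac12\big)B(t)\,dt=-\f{1}{12\pi}\int_{-1}^1\f{x^2h(x)^2}{1-h(x)^2}\,\f{dx}{(1-x^2)^{1/2}} .
\end{equation}

Section \ref{s4} addresses the main difficulty, namely that the spectrum does not carry the label $m$. Since multiplication by $2$ permutes the residues modulo $2k+1$, different functions $B$ can produce the same unlabelled numbers $B(|m|/N)$ for every $k$ (cf.\ Remark \ref{r4.1}). We show that in the analytic case every such ambiguity involves the reflection $t\mapsto1-t$. This reflection reverses the sign of the left-hand side of \eqref{1.5} and is therefore excluded.

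In Section \ref{s5} we show that analyticity cannot be dropped from \eqref{1.3}. Theorem \ref{t5.2} provides smooth Zoll metrics $g$ and $\wti g$ which are not isospectral, although
\begin{equation} \label{1.6}
\la_j(\wti g)-\la_j(g)\underset{j\to\infty}{=}O\big(j^{-J}\big) \ \text{ for every } J\in\bbN .
\end{equation}
Their wave traces thus differ by a smooth function. Guillemin and Hezari \cite[Sect.\ 1.1]{GH12} asked whether such a pair of compact manifolds exists. Section \ref{s6} lists what is left open.

Lemma \ref{l2.1} uses a scalar analogue of the formulas tying boundary data maps to the resolvent in Clark, Gesztesy, and Mitrea \cite{CGM10}. For eigenvalue clusters and band invariants we refer to \cite{CdV79}, \cite{CdV80}, \cite{DG75}, \cite{We77}, \cite{Ze97}. The principal band invariant of a Zoll surface was expressed through Jacobi fields in \cite{Ze96}, and resolvent traces at fixed angular momentum were used by Engman \cite{En97}. Mirror-symmetric spheres of revolution were treated in \cite{Be76}, \cite{BH84}; the only mirror-symmetric metric among the $g_h$ is the round one. Inverse results for the \emph{labelled} spectrum appear in \cite{DMS16}, \cite{Gu95}, and for the length spectrum in \cite{AM26}. The fact that two terms of the semiclassical spectrum determine a single well up to local reflections is due to Colin de Verdi\`ere \cite{CdV11}. The use of such reflections in Section \ref{s5} follows \cite{CdV11}, \cite{FK05}, and \cite{GH12}.

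We close with some notation. We write $\bbN_0=\bbN\cup\{0\}$, and $N$ always stands for $k+\f12$. Objects attached to a second metric carry a tilde. Finally, for $x\in[-1,1]$ we abbreviate
\begin{equation} \label{1.7}
\sigma(x)=1-x^2, \quad w(x)=\f{h(x)^2}{1-h(x)^2}, \quad \phi(x)=x^2\sigma(x)w(x).
\end{equation}
By \eqref{1.1}, $\phi$ is even and nonnegative, $\phi=O(x^4)$ at $x=0$, and $\phi=O(\sigma^3)$ at $x=\pm1$.

\section{Boundary Data Maps for Spherical Caps} \label{s2}

Throughout this section we assume \eqref{1.1}. Introduce $y\in\bbR$ and $\rho$ by
\begin{equation} \label{2.1}
dy=\f{1+h(\cos\te)}{\sin\te}\,d\te, \quad \rho(y)=\sin^2(\te), \ \text{ so that } \ g_h=\rho(y)\big(dy^2+d\varphi^2\big).
\end{equation}
The function $\rho$ and all of its derivatives decay exponentially as $|y|\to\infty$. On functions $u(y)e^{im\varphi}$, $m\in\bbZ$, the Laplacian acts as a self-adjoint operator $L_m$ in $L^2(\bbR;\rho\,dy)$, with eigenvalue equation
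\begin{equation} \label{2.2}
-u''+m^2u=z\rho u .
\end{equation}
For $m\neq0$ its form domain is $H^1(\bbR)$. The eigenvalues of $L_m=L_{-m}$ are simple, and we list them in increasing order as $\la_{k,m}$, $k=|m|,|m|+1,\dots$. For the round sphere, $\la_{k,m}=k(k+1)$.

Let $m\geq1$ and $z\leq0$, and let $u_\pm(z,\cdot)$ be positive solutions of \eqref{2.2} that decay at $\pm\infty$. Cutting the sphere along the parallel at height $y$ produces two caps. The boundary data map of the cut surface is the diagonal $2\times2$ matrix with entries
\begin{equation} \label{2.3}
M_-(z,y)=\f{u_-'(z,y)}{u_-(z,y)}, \quad M_+(z,y)=-\f{u_+'(z,y)}{u_+(z,y)} .
\end{equation}
These are the Dirichlet-to-Neumann maps of the two caps, in the conformal coordinate $y$. Gluing the caps together again gives the following formula.

\begin{lemma} \label{l2.1}
Let $m\geq1$ and $z\leq0$. Then
\begin{equation} \label{2.4}
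\sum_{k\geq m}\f{1}{\la_{k,m}-z}=\int_{\bbR}\f{\rho(y)\,dy}{M_-(z,y)+M_+(z,y)} .
\end{equation}
\end{lemma}
\begin{proof}
The integral kernel of $(L_m-z)^{-1}$ with respect to $\rho\,dy$ is
\begin{equation}
G(z,y,y')=\f{u_-(z,\min(y,y'))\,u_+(z,\max(y,y'))}{u_-'u_+-u_-u_+'},
\end{equation}
and hence $G(z,y,y)=[M_-(z,y)+M_+(z,y)]^{-1}$. The resolvent is a positive operator with a continuous kernel, so its trace is the integral of the diagonal.
\end{proof}

The identity $G=(M_-+M_+)^{-1}$ is Krein's formula for the cut, evaluated on the cut. Thus \eqref{2.4} is the Herglotz representation of $(M_-+M_+)^{-1}$, integrated over all parallels (cf.\ \cite{CGM10} for regular endpoints).

We evaluate \eqref{2.4} at $z=-sm^2$, with $s\geq0$ fixed. There are no turning points in this regime. Put $Q=1+s\rho$, and define, as in the classical Riccati expansion (cf.\ \cite{GD75}),
\begin{equation} \label{2.6}
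S_0=Q^{1/2}, \quad S_j=-\f{1}{2S_0}\bigg(S_{j-1}'+\sum_{i=1}^{j-1}S_iS_{j-i}\bigg), \quad j\in\bbN .
\end{equation}
Each $S_j$ is a polynomial in $Q^{\pm1/2}$ and the derivatives of $Q$, and each of its monomials contains exactly $j$ differentiations. In particular,
\begin{equation} \label{2.7}
S_2=\f{Q''}{8Q^{3/2}}-\f{5(Q')^2}{32Q^{5/2}} .
\end{equation}

\begin{lemma} \label{l2.2}
Let $s\geq0$ and $J\in\bbN$. Then, uniformly for $y\in\bbR$,
\begin{equation} \label{2.8}
M_\mp\big(-sm^2,y\big)\underset{m\to\infty}{=}\sum_{j=0}^J(\pm1)^jm^{1-j}S_j(y)+O\big(m^{-J}\big).
\end{equation}
\end{lemma}
\begin{proof}
By the reflection $y\mapsto-y$, it suffices to treat $M=M_-$. The solution $u=u_-$ of $u''=m^2Qu$ is positive and increasing, and $1\leq Q\leq1+s$. Hence $(u')^2-m^2u^2$ and $(1+s)m^2u^2-(u')^2$ are nondecreasing. Both vanish at $-\infty$, so $m\leq M\leq(1+s)^{1/2}m$.

Let $P$ be the sum in \eqref{2.8}. One has $M'+M^2=m^2Q$, while \eqref{2.6} gives $P'+P^2=m^2Q+R$ with $\sup|R|=O(m^{1-J})$. The bounded function $E=M-P$ therefore solves $E'+(M+P)E=-R$. For large $m$ one has $M+P\geq m$, and so
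\begin{equation}
|E(y)|\leq\int_{-\infty}^ye^{-m(y-y')}|R(y')|\,dy'=O\big(m^{-J}\big). \qedhere
\end{equation}
\end{proof}

\begin{theorem} \label{t2.3}
Assume \eqref{1.1} and let $s\geq0$. Then there is an asymptotic expansion
\begin{equation} \label{2.10}
\tau_m(s;h):=\sum_{k\geq m}\f{1}{\la_{k,m}+sm^2}\underset{m\to\infty}{\sim}\sum_{j\geq0}\f{I_j(s;h)}{m^{2j+1}}, \quad I_j(s;h)=\int_\bbR\rho\,T_j\,dy .
\end{equation}
Here $T_j$ is a universal polynomial in $Q^{\pm1/2}$ and the derivatives of $Q$, with $2j$ differentiations in each monomial. Moreover, $I_0(s;h)=I_0(s;0)$, and
\begin{equation} \label{2.11}
I_1(s;h)-I_1(s;0)=\f18\,\f{d}{ds}\int_{-1}^1\f{s^2\phi(x)\,dx}{[1+s\sigma(x)]^{5/2}} .
\end{equation}
\end{theorem}
\begin{proof}
The terms with odd $j$ in \eqref{2.8} cancel in $M_-+M_+$. Inverting the resulting series and using \eqref{2.4} gives \eqref{2.10}, with $T_0=1/(2S_0)$ and $T_1=-S_2/(2Q)$. In the variable $x=\cos\te$ one has
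\begin{equation} \label{2.12}
\rho=\sigma(x), \quad \rho\,|dy|=[1+h(x)]\,|dx|, \quad (\rho')^2\,|dy|=\f{4x^2\sigma(x)}{1+h(x)}\,|dx| .
\end{equation}
Since $h$ is odd, $I_0$ does not depend on $h$. By \eqref{2.7} and an integration by parts,
\begin{align}
I_1(s;h)&=\int_\bbR\bigg(-\f{s\rho\rho''}{16Q^{5/2}}+\f{5s^2\rho(\rho')^2}{64Q^{7/2}}\bigg)dy
=\int_\bbR(\rho')^2\bigg(\f{s}{16Q^{5/2}}-\f{5s^2\rho}{64Q^{7/2}}\bigg)dy \notag\\
&=\f1{32}\,\f{d}{ds}\int_\bbR\f{s^2(\rho')^2}{Q^{5/2}}\,dy .
\end{align}
Now insert \eqref{2.12}. The even part of $(1+h)^{-1}$ is $(1-h^2)^{-1}=1+w$, which proves \eqref{2.11}.
\end{proof}

\section{The Band Function and Its Sum Rules} \label{s3}

We use the following known description of the labelled spectrum.

\begin{theorem}[Colin de Verdi\`ere {\cite[Sect.\ 6]{CdV80}}; see also \cite{We77}, \cite{Ze98}] \label{t3.1}
Assume \eqref{1.1}. There are real-valued $B_i\in C^\infty([0,1])$, $i\in\bbN_0$, such that for every $J\in\bbN$,
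\begin{equation} \label{3.1}
\la_{k,m}\underset{k\to\infty}{=}k(k+1)+\sum_{i=0}^{J-1}N^{-i}B_i(|m|/N)+O\big(N^{-J}\big),
\end{equation}
uniformly for $|m|\leq k$.
\end{theorem}

The result in \cite{CdV80} covers all spheres of revolution with a single, nondegenerate equator. It represents $\la_{k,m}$ as the value at $(m,N)$ of a classical symbol of order two without a term of order one. The principal part of this symbol is the classical energy as a function of the action variables. For $g_h$ it equals $N^2$, because the odd function $h$ does not contribute to the action integral.

We write $B=B_0$ for the band function. By \eqref{3.1}, for large $k$ the eigenvalues $\la_j(g_h)$ with $k^2\leq j<(k+1)^2$ are exactly the $\la_{k,m}$, $|m|\leq k$. We call them the $k$th cluster.

\begin{lemma} \label{l3.2}
Let $h$ and $\wti h$ satisfy \eqref{1.1}, let $i\in\bbN_0$, and suppose that $B_l=\wti B_l$ for $l<i$. Then for $s\geq0$,
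\begin{equation} \label{3.2}
\lim_{m\to\infty}m^{i+3}\big[\tau_m(s;h)-\tau_m\big(s;\wti h\big)\big]
=-\int_0^1\f{t^{i+2}\big[B_i(t)-\wti B_i(t)\big]}{(1+st^2)^2}\,dt .
\end{equation}
\end{lemma}
\begin{proof}
Let $D=B_i-\wti B_i$. By \eqref{3.1}, uniformly for $k\geq m$,
\begin{equation}
\f{1}{\la_{k,m}+sm^2}-\f{1}{\wti\la_{k,m}+sm^2}=-\f{D(m/N)+O(N^{-1})}{N^i(N^2+sm^2)^2} .
\end{equation}
After multiplication by $m^{i+3}$, the sum over $k\geq m$ is a Riemann sum with mesh $1/m$ in the variable $\nu=N/m$, up to $O(m^{-1})$. It converges to $-\int_1^\infty\nu^{-i}(\nu^2+s)^{-2}D(1/\nu)\,d\nu$. Substitute $t=1/\nu$.
\end{proof}

Comparing with the round sphere gives the main result of this section.

\begin{theorem} \label{t3.3}
Assume \eqref{1.1}. Then
\begin{equation} \label{3.4}
\int_0^1\f{t^2B(t)}{1+st^2}\,dt=-\f s8\int_{-1}^1\f{\phi(x)\,dx}{[1+s\sigma(x)]^{5/2}}, \quad s\geq0 .
\end{equation}
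Consequently, the following hold. \\
$(i)$ $B$ determines $h^2$. \\
$(ii)$ If $h$ is real-analytic on $[-1,1]$, then $B$ is real-analytic on $[0,1]$. \\
$(iii)$ $\int_0^1B(t)\,dt=0$, and \eqref{1.5} holds. In particular,
\begin{equation} \label{3.5}
\int_0^1\big(t-\tfrac12\big)B(t)\,dt<0 \ \text{ unless } h\equiv0 .
\end{equation}
\end{theorem}
\begin{proof}
Apply Lemma \ref{l3.2} with $i=0$ and $\wti h=0$. By Theorem \ref{t2.3}, the left-hand side of \eqref{3.2} is given by \eqref{2.11}. The right-hand side is the $s$-derivative of $-\int_0^1st^2(1+st^2)^{-1}B(t)\,dt$. Integrating from $0$ to $s$ and dividing by $s$ proves \eqref{3.4}.

$(i)$ A comparison of Taylor coefficients at $s=0$ in \eqref{3.4} gives
\begin{equation} \label{3.6}
\int_0^1t^{2j+2}B(t)\,dt=\f{\Gamma(j+\f32)}{6\pi^{1/2}(j-1)!}\int_{-1}^1\phi(x)\sigma(x)^{j-1}\,dx, \quad j\in\bbN .
\end{equation}
Since $\phi$ is even, these moments determine $\phi$, hence $w$ and $h^2$.

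$(ii)$ Write $\phi(x)=\psi(x^2)$, where $\psi$ is real-analytic on $[0,1]$ and $\psi(v)=O(v^2)$ at $v=0$. The function
\begin{equation} \label{3.7}
F(v)=\int_{-1}^1\f{\psi\big((1-v)\xi^2\big)}{(1-\xi^2)^{1/2}}\,d\xi=\int_{\{\sigma>v\}}\f{\phi(x)\,dx}{[\sigma(x)-v]^{1/2}}
\end{equation}
is real-analytic on $[0,1]$, and $F(1)=F'(1)=0$. Two integrations by parts and Fubini's theorem give, for $j\in\bbN$,
\begin{align}
\int_0^1t^{2j+2}F''(t^2)\,dt&=\tfrac12\big(j+\tfrac12\big)\big(j-\tfrac12\big)\int_0^1v^{j-3/2}F(v)\,dv \notag\\
&=\f{\pi^{1/2}\,\Gamma(j+\f32)}{2(j-1)!}\int_{-1}^1\phi(x)\sigma(x)^{j-1}\,dx .
\end{align}
By \eqref{3.6} and the Weierstrass approximation theorem,
\begin{equation} \label{3.9}
B(t)=(3\pi)^{-1}F''\big(t^2\big), \quad t\in[0,1].
\end{equation}

$(iii)$ Multiply \eqref{3.4} by $s$ and let $s\to\infty$. The left-hand side tends to $\int_0^1B\,dt$. Since $\phi=O(\sigma^3)$, the right-hand side is $O(s^{-1/2})$. Thus $\int_0^1B\,dt=0$. Next, multiply \eqref{3.4} by $s^{-1/2}$ and integrate over $(0,\infty)$. Both double integrals converge absolutely, and
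\begin{equation}
\int_0^\infty\f{t^2s^{-1/2}\,ds}{1+st^2}=\pi t, \quad \int_0^\infty\f{s^{1/2}\,ds}{(1+s\sigma)^{5/2}}=\f{2}{3\sigma^{3/2}} .
\end{equation}
Hence $\pi\int_0^1tB\,dt=-\f1{12}\int_{-1}^1\phi\,\sigma^{-3/2}\,dx$, which is \eqref{1.5}.
\end{proof}

\begin{example} \label{e3.4}
Let $\varepsilon>0$ and $h(x)=\varepsilon^{1/2}x\sigma(x)[1+\varepsilon x^2\sigma(x)^2]^{-1/2}$, so that $w=\varepsilon x^2\sigma^2$. Then \eqref{3.9} gives
\begin{equation}
B(t)=\f{\varepsilon}{64}\big[16-120(1-t^2)+210(1-t^2)^2-105(1-t^2)^3\big].
\end{equation}
Direct integration yields $\int_0^1B\,dt=0$ and $\int_0^1tB\,dt=-\varepsilon/512$, in agreement with \eqref{1.5}.
\end{example}

\section{Recovering the Band Function from the Unlabelled Spectrum} \label{s4}

We first describe the ambiguity that has to be excluded.

\begin{remark} \label{r4.1}
Let $G$ be even and $2$-periodic, for instance, $G(t)=\cos(\pi t)$. Then $G(m/N)=G(2m/(2k+1))$ depends only on $m$ modulo $2k+1$. Hence, for every $k$, the families $\{G(m/N)\}_{|m|\leq k}$ and $\{G(2m/N)\}_{|m|\leq k}$ are permutations of each other. So the form of \eqref{1.4} alone does not allow one to recover $B$, even among analytic functions. Note that $G(2t)$ is invariant under $t\mapsto1-t$.
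\end{remark}

In the next three lemmas, $h$ and $\wti h$ satisfy \eqref{1.1}, and
\begin{equation} \label{4.1}
\la_j(g_{\wti h})-\la_j(g_h)\underset{j\to\infty}{=}o\big(j^{-1/2}\big).
\end{equation}
Put $\mu_{k,m}=\la_{k,m}-k(k+1)$. By \eqref{4.1}, the families $\{\mu_{k,m}\}_{|m|\leq k}$ and $\{\wti\mu_{k,m}\}_{|m|\leq k}$ can be matched bijectively with an error $o(N^{-1})$. Averaging over the $k$th cluster and letting $k\to\infty$ gives
\begin{equation} \label{4.2}
\int_0^1f(B(t))\,dt=\int_0^1f\big(\wti B(t)\big)\,dt, \quad f\in C(\bbR).
\end{equation}

To obtain more, we look at the clusters on the scale $N^{-1}$. Call $c\in\bbR$ \emph{good} if, for both $B$ and $\wti B$, it is neither a critical value nor the value at a rational point of $[0,1]$. By Sard's theorem, almost every $c$ is good. For good $c$, the sets $Z=B^{-1}(c)$ and $\wti Z=\wti B^{-1}(c)$ are finite and consist of irrational numbers. Given a continuous, compactly supported $f$ and $t\in Z$, define the continuous $1$-periodic function
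\begin{equation} \label{4.3}
P_t(u)=\sum_{n\in\bbZ}f\big(B'(t)(n-u)+B_1(t)\big), \quad u\in\bbR .
\end{equation}
Define $\wti P_t$, $t\in\wti Z$, in the same way.

\begin{lemma} \label{l4.2}
Assume \eqref{4.1}, and let $c$ be good. Then
\begin{equation} \label{4.4}
\sum_{t\in Z}P_t(Nt)-\sum_{t\in\wti Z}\wti P_t(Nt)\underset{k\to\infty}{\longrightarrow}0 .
\end{equation}
\end{lemma}
\begin{proof}
If $N(\mu_{k,m}-c)$ lies in a fixed compact set, then $B(|m|/N)=c+O(N^{-1})$. Since $c$ is good, it follows that $|m|=Nt+O(1)$ for some $t\in Z$. For all $m$ of the latter form, \eqref{3.1} and Taylor's formula give
\begin{equation}
N(\mu_{k,m}-c)=B'(t)(|m|-Nt)+B_1(t)+O\big(N^{-1}\big).
\end{equation}
Only boundedly many $m$ are involved, and $f$ is uniformly continuous. Hence
\begin{equation} \label{4.6}
\sum_{|m|\leq k}f\big(N(\mu_{k,m}-c)\big)=2\sum_{t\in Z}P_t(Nt)+o(1),
\end{equation}
and likewise for $\wti h$. By the matching of the two clusters, the two left-hand sides differ by $o(1)$.
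\end{proof}

We write $\cM[a_k]=\lim_{K\to\infty}K^{-1}\sum_{k=1}^Ka_k$ for the mean of a sequence. The next lemma exploits the positivity of the terms in \eqref{4.4}.

\begin{lemma} \label{l4.3}
Assume \eqref{4.1}, and suppose that $B$ is real-analytic on $[0,1]$ and nonconstant. Then the same is true of $\wti B$.
\end{lemma}
\begin{proof}
By \eqref{4.2}, $\wti B$ is nonconstant. Let $c$ be good and $r\in\wti Z$. We claim that
\begin{equation} \label{4.7}
ar+b\in Z \ \text{ for some } a,b\in\bbQ .
\end{equation}
Otherwise, $1,r,t$ are rationally independent for every $t\in Z$. Take $f\geq0$, multiply \eqref{4.4} by $\wti P_r(Nr)$, and pass to means. Weyl's equidistribution theorem gives
\begin{equation}
\int_0^1\wti P_r^{\,2}\,du\leq\sum_{t\in Z}\cM\big[\wti P_r(Nr)P_t(Nt)\big]=\int_0^1\wti P_r\,du\ \sum_{t\in Z}\int_0^1P_t\,du .
\end{equation}
In view of \eqref{4.3}, this implies $\int_\bbR f^2\,du\leq\big(\int_\bbR f\,du\big)^2\sum_{t\in Z}|B'(t)|^{-1}$. This fails for $f\not\equiv0$ with sufficiently small support, which proves \eqref{4.7}.

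The image of Lebesgue measure under $B$ is absolutely continuous. By \eqref{4.2}, the same holds for $\wti B$, so $\wti B(r)$ is good for almost every $r\in[0,1]$. By \eqref{4.7}, almost every $r$ therefore belongs to one of the countably many sets
\begin{equation}
C_{a,b}=\big\{r\in[0,1]\,\big|\,ar+b\in[0,1],\ \wti B(r)=B(ar+b)\big\}, \quad a,b\in\bbQ .
\end{equation}
Each $C_{a,b}$ has only countably many isolated points, and a smooth function vanishes to infinite order at a nonisolated zero. Thus, for almost every $r$ there are $a,b$ such that
\begin{equation} \label{4.10}
\wti B^{(d)}(r)=a^dB^{(d)}(ar+b) \ \text{ for all } d\in\bbN_0 .
\end{equation}
Since $B$ is analytic and nonconstant, there are $d_0\in\bbN$ and $\delta>0$ such that $\max_{1\leq d\leq d_0}|B^{(d)}|\geq\delta$ on $[0,1]$. The first $d_0$ derivatives of $\wti B$ are bounded, so \eqref{4.10} forces $|a|\leq C$, with $C$ independent of $r$. Moreover, $|B^{(d)}|\leq C_1^{d+1}d!$ on $[0,1]$ for some $C_1$. Hence $\big|\wti B^{(d)}\big|\leq C^dC_1^{d+1}d!$ almost everywhere, and by continuity everywhere. So $\wti B$ is real-analytic on $[0,1]$.
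\end{proof}

\begin{lemma} \label{l4.4}
Assume \eqref{4.1}, and suppose that $B$ and $\wti B$ are real-analytic on $[0,1]$ and nonconstant. Then at least one of the identities
\begin{equation} \label{4.11}
B(t)=\wti B(t), \quad B(t)=\wti B(1-t), \quad B(t)=B(1-t), \quad \wti B(t)=\wti B(1-t)
\end{equation}
holds for all $t\in[0,1]$.
\end{lemma}
\begin{proof}
Let $c$ be a good number in the range of $B$. For $t,t'\in Z\cup\wti Z$, write $t\prec t'$ if $t'-\ell t\in\bbZ$ for some $\ell\in\bbZ$ with $|\ell|\geq2$. This relation has no cycles, since a cycle would make $t$ rational. Hence the finite, nonempty set $Z\cup\wti Z$ contains a point $\eta$ without a predecessor. The assertion is symmetric in $B$ and $\wti B$, so we may assume that $\eta\in Z$.

Let $P$ be continuous and $1$-periodic, and let $t$ be irrational. Approximation by trigonometric polynomials shows that
\begin{equation} \label{4.12}
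\cM\big[P(Nt)e^{-2\pi iN\eta}\big]=
\begin{cases}
(-1)^{\ell t-\eta}\displaystyle\int_0^1P(u)e^{-2\pi i\ell u}\,du & \text{if $\ell t-\eta\in\bbZ$, $\ell\in\bbZ$}, \\[2mm]
0 & \text{if there is no such $\ell$}.
\end{cases}
\end{equation}
Multiply \eqref{4.4} by $e^{-2\pi iN\eta}$ and pass to means. By the choice of $\eta$, only $\ell=\pm1$ can occur, so only the points $t=\eta$ and $t=1-\eta$ can contribute. The term $P_\eta$ contributes
\begin{equation}
\int_\bbR f\big(B_1(\eta)-B'(\eta)u\big)e^{-2\pi iu}\,du,
\end{equation}
which is nonzero for suitable $f$. Some other term must cancel it. Therefore $\eta\in\wti Z$, or $1-\eta\in\wti Z$, or $1-\eta\in Z$.

We conclude that for each good $c$ in the range of $B$, one of the equations in \eqref{4.11} has a solution $t$ at which both sides equal $c$. There are uncountably many such $c$, so one of these equations has infinitely many solutions. By analyticity it holds identically.
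\end{proof}

We can now prove the main theorem of the paper.

\begin{theorem} \label{t4.5}
Let $g$ be a real-analytic metric of revolution on $S^2$, all of whose geodesics are closed. Let $\wti g$ be any smooth metric of revolution on $S^2$ such that
\begin{equation} \label{4.14}
\la_j(\wti g)-\la_j(g)\underset{j\to\infty}{=}o\big(j^{-1/2}\big).
\end{equation}
Then $\wti g$ is isometric to $g$. In particular, this is the case if $\wti g$ and $g$ are isospectral.
\end{theorem}
\begin{proof}
After scaling both metrics, we may assume that $g=g_h$ with $h$ real-analytic.

We first show that $\wti g$ is a Zoll metric, by an argument going back to \cite{DG75}. By \eqref{3.1} and \eqref{4.14}, the distance from $\la_j(\wti g)^{1/2}$ to $\bbZ+\f12$ tends to zero. Hence $U=\exp\big(2\pi i(-\Delta_{\wti g})^{1/2}\big)$ differs from $-I$ by a compact operator. So $U^{-1}AU-A$ is compact for every pseudodifferential operator $A$ of order zero. By Egorov's theorem, the principal symbol of every such $A$ is invariant under the geodesic flow at time $2\pi$. Thus all geodesics of $\wti g$ are closed. By Weyl's law, $\wti g$ has area $4\pi$. The classification recalled in Section \ref{s1} now shows that $\wti g$ is isometric to $g_{\wti h}$ for some $\wti h$ satisfying \eqref{1.1}, and \eqref{4.1} holds.

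If $B$ is constant, then so is $\wti B$ by \eqref{4.2}. Then \eqref{3.5} gives $h\equiv\wti h\equiv0$.

Suppose that $B$ is nonconstant. By Theorem \ref{t3.3}\,$(ii)$ and Lemma \ref{l4.3}, both $B$ and $\wti B$ are real-analytic and nonconstant. In particular, neither $h$ nor $\wti h$ vanishes identically. By \eqref{3.5}, the functional $G\mapsto\int_0^1(t-\f12)G(t)\,dt$ is strictly negative on both $B$ and $\wti B$. This functional changes sign when $G(t)$ is replaced by $G(1-t)$. Hence the last three identities in \eqref{4.11} are impossible, and Lemma \ref{l4.4} gives $B=\wti B$.

By Theorem \ref{t3.3}\,$(i)$, $\wti h^2=h^2$. The analytic function $h$ has finitely many zeros, each of finite order. Between consecutive zeros, $\wti h=h$ or $\wti h=-h$. Since $\wti h$ is smooth, the sign cannot change across a zero of finite order. Thus $\wti h\equiv h$ or $\wti h\equiv-h$, and in both cases the metrics are isometric.
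\end{proof}

\section{Smooth Zoll Surfaces with the Same Wave Invariants} \label{s5}

If $h$ is merely smooth, then $h^2$ need not determine $h$ up to a global sign. To distinguish the resulting metrics, we use an exact trace formula for the modes with $m=0$.

\begin{lemma} \label{l5.1}
Assume \eqref{1.1}, and let $\Phi(x)=\int_x^1h(x')\,dx'$. Then
\begin{equation} \label{5.1}
\sum_{k\geq1}\f{1}{\la_{k,0}}=1+\int_{-1}^1\f{x^2\Phi(x)^2}{(1-x^2)^2}\,dx,
\end{equation}
and this number is determined by the unlabelled spectrum of $g_h$.
\end{lemma}
\begin{proof}
Since $L_m=L_{-m}$ and $L_0$ has simple spectrum, the $\la_{k,0}$ are exactly the eigenvalues of odd multiplicity (cf.\ \cite{Be76}, \cite{BH84}). This proves the last assertion.

Let $a(y)=\int_{-\infty}^y\rho\,dy'$, so that $a(\infty)=2$. For real $u$ with $u'\in L^2(\bbR)$ and $\int_\bbR u\rho\,dy=0$, one has
\begin{align}
\int_\bbR u^2\rho\,dy&=\f12\iint_{y<y'}[u(y')-u(y)]^2\rho(y)\rho(y')\,dy\,dy' \notag\\
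&=\f12\iint_{\bbR^2}a(\min(y,y'))\,[2-a(\max(y,y'))]\,u'(y)u'(y')\,dy\,dy' .
\end{align}
The quadratic form of $L_0$ is $\int_\bbR(u')^2\,dy$. Hence the positive operator on $L^2(\bbR)$ with the continuous kernel $\f12a(\min(y,y'))[2-a(\max(y,y'))]$ has the eigenvalues $1/\la_{k,0}$, $k\geq1$. Its trace is $\f12\int_\bbR a(2-a)\,dy$.

By \eqref{2.12}, $a=1-x+\Phi(x)$, and $\Phi$ is even. Discarding the odd part of the integrand, we find that the trace equals
\begin{equation}
\f12\int_{-1}^1\f{[1-(x-\Phi)^2](1+h)}{1-x^2}\,dx=1+\f12\int_{-1}^1\f{2x\Phi h-\Phi^2}{1-x^2}\,dx .
\end{equation}
Since $2\Phi h=-(\Phi^2)'$ and $\Phi=O(\sigma^2)$, an integration by parts gives \eqref{5.1}.
\end{proof}

\begin{theorem} \label{t5.2}
Let $h_1$ and $h_2$ satisfy \eqref{1.1}. Suppose that they have disjoint supports, are nonnegative on $[0,1]$, and that neither vanishes identically. Then the Zoll metrics $g=g_{h_1+h_2}$ and $\wti g=g_{h_1-h_2}$ satisfy \eqref{1.6}, but they are not isospectral. In particular,
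\begin{equation} \label{5.4}
\sum_{j\geq0}\Big(e^{-it\la_j(g)^{1/2}}-e^{-it\la_j(\wti g)^{1/2}}\Big)
\end{equation}
is a smooth function of $t\in\bbR$ which does not vanish identically.
\end{theorem}
\begin{proof}
Put $h=h_1+h_2$ and $\wti h=h_1-h_2$. By \eqref{2.1} and Theorem \ref{t2.3},
\begin{equation}
I_j(s;h)=\int_0^\pi\mathcal T_j[h](\te)\,d\te,
\end{equation}
where $\mathcal T_j[h](\te)$ depends on $h$ only through its germ at $\cos\te$. Each monomial of $T_j$ contains an even number of differentiations, and $h$ is odd. Therefore $\mathcal T_j[-h](\te)=\mathcal T_j[h](\pi-\te)$. Near $\supp h_2$ one has $\wti h=-h$, and off $\supp h_2$ one has $\wti h=h$. Since $\supp h_2$ is symmetric about $0$, it follows that $I_j(s;h)=I_j\big(s;\wti h\big)$ for all $j$ and $s$.

Thus the left-hand side of \eqref{3.2} vanishes for every $i$. If $B_l=\wti B_l$ for $l<i$, expanding the right-hand side at $s=0$ shows that $t^{i+2}\big(B_i-\wti B_i\big)$ is orthogonal to all even polynomials on $[0,1]$. So $B_i=\wti B_i$, and by induction this holds for all $i$. By \eqref{3.1}, $\la_{k,m}-\wti\la_{k,m}=O(N^{-J})$ for every $J$, uniformly in $m$. Arranging each cluster in increasing order preserves this bound. This proves \eqref{1.6} and the smoothness of \eqref{5.4}.

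Finally, the functions $\Phi_l(x)=\int_x^1h_l\,dx'$, $l=1,2$, are nonnegative, and they are positive near $x=0$. The values of \eqref{5.1} for $g$ and $\wti g$ therefore differ by
\begin{equation}
4\int_{-1}^1\f{x^2\Phi_1(x)\Phi_2(x)}{(1-x^2)^2}\,dx>0 .
\end{equation}
By Lemma \ref{l5.1}, the two spectra are different.
\end{proof}

\begin{remark} \label{r5.3}
Scaling $h_1$ and $h_2$ by a small factor makes both metrics arbitrarily close to the round one in the $C^\infty$ topology. In particular, they can be taken to have positive curvature.
\end{remark}

\section{Questions Left Open} \label{s6}

Theorem \ref{t4.5} compares $g$ only with metrics of revolution. The first step of its proof shows that any metric on $S^2$ satisfying \eqref{4.14} has a periodic geodesic flow, but we do not prove that it must admit a circle action.

We also do not decide whether a Zoll surface of revolution that is smooth, but not analytic, is determined by its exact spectrum. By Theorem \ref{t5.2}, a proof of this would have to use information that is invisible in the eigenvalue asymptotics, such as \eqref{5.1}.

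\end{document}
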